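# Potential good reduction of K3 surfaces, for all primes and all degrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a K3 surface over a henselian discretely valued field of residue characteristic $p>0$ has potentially good reduction if and only if its second $\ell$-adic cohomology is potentially unramified. There is no restriction on $p$ or on the degree of a polarization, and semistable reduction is not assumed. This settles the good reduction conjecture for K3 surfaces.

## 1. Introduction

Let $\mathcal O_K$ be a henselian discrete valuation ring with fraction field $K$ and residue characteristic $p>0$. A K3 surface over $K$ has *good reduction* if it is the generic fibre of a smooth proper algebraic space over $\mathcal O_K$. It has *potentially good reduction* if this holds after a finite extension of $K$.

**Theorem A.** *Let $X$ be a K3 surface over $K$ and let $\ell\ne p$. Then $X$ has potentially good reduction if and only if inertia acts on $H^2(X_{\overline K},\mathbb Q_\ell)$ through a finite quotient.*

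The "only if" direction is smooth and proper base change. For $K$ of characteristic zero, the converse is the good reduction conjecture, stated in [BY, §1.1].

### Previous results

* Matsumoto [Mat], building on Maulik [Mau], proved the converse when $X$ has an ample class $\xi$ with $p>\xi^2+4$.
* The converse holds if $X$ potentially has a semistable model with trivial canonical sheaf. This is assumption $(\star)$ of Liedtke–Matsumoto [LM]. The results of [LM], [CLL] and [Ta] are conditional on it.
* The best general result I know is due to Bragg–Yang [BY], combined with the Hecke orbit theorem of D'Addezio–van Hoften [DvH]. It gives the converse in mixed characteristic when **$p>2$ and $X$ has a line bundle of degree prime to $p$**.

Theorem A removes both hypotheses. It covers all K3 surfaces at $p=2$, and those at odd $p$ on which every line bundle has degree divisible by $p$. It also covers equal characteristic and imperfect residue fields. The proof does not use Hecke orbits. We do not prove $(\star)$ for surfaces with infinite monodromy.

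**Corollary B.** *The following hold for every $p$.*

1. *Suppose that $K$ has characteristic zero and perfect residue field, and that $H^2(X_{\overline K},\mathbb Q_\ell)$ is unramified. Then $X$ has a projective model over $\mathcal O_K$ whose special fibre is a K3 surface with at worst rational double points. Moreover, $X$ has good reduction over a finite unramified extension.*
2. *A K3 surface with complex multiplication over a number field has potentially good reduction at every finite place.*
3. *Let $q$ be a power of $p$, and let $\prod(1-\gamma_iT)\in\mathbb Q[T]$ satisfy the necessary conditions (1)–(5) of [Ta, Theorem 1]. Then, for some $n\geq1$, the polynomial $\prod(1-\gamma_i^nT)$ is the transcendental $L$-function of a K3 surface over $\mathbb F_{q^n}$.*

Part (3) was proved under $(\star)$ in [Ta], and under restrictions on $p$ in [It].

### Method

Gatine [Ga] turns reduction problems for families into extension problems on integral models of Shimura varieties. He transfers these along the period map by taking the closure of a graph and testing it on $p$-adic integral points. Good reduction of the individual K3 surfaces is a hypothesis there. We use the same device to prove it.

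If the Kuga–Satake reduction is not supersingular, weights produce a non-uniruled component in a regular model. The minimal model program then removes all other components (§3).

At a supersingular point of the integral period space, the closure of the graph of the period map shows that good reduction spreads from one lift to all lifts. Special endomorphisms provide a lift of degree two (§5).

In degree two we compare invariant theory with the integral period space (§6). This is an arithmetic version of the comparisons of Shah [Sh] and Looijenga [Lo], with integrality tested at non-supersingular points. A last pointwise-to-global argument passes from $p$-adic fields to arbitrary $K$ (§7).

## 2. Conventions and standard tools

Put $k=\overline{\mathbb F}_p$ and $W=W(k)$. We abbreviate "rational double point" to RDP. Until §7, $K$ is a finite extension of $\mathbb Q_p$, which we enlarge freely. We use the following results.

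**(T1) Lifting points.** Let $Y$ be of finite type over $\mathbb Z_{(p)}$ or $\mathcal O_K$, and let $Y^\circ$ be dense and open in its generic fibre. Every $k$-point in the closure of $Y^\circ$ lifts to a $\overline{\mathbb Z}_p$-point with generic point in $Y^\circ$.

**(T2) Simultaneous resolution** [Ar]. A flat proper family of RDP surfaces over $\mathcal O_K$ has a simultaneous minimal resolution, as an algebraic space, after a finite extension of $K$.

**(T3) Regular models** [CP], [BMP+, §2]. A normal projective model of a smooth surface is dominated by a regular projective model with the same generic fibre, whose reduced special fibre has simple normal crossings.

**(T4) Removing multiplicities** [Ep]. After a finite extension of $K$, the normalized base change of a given model has generically reduced special fibre.

**(T5) Minimal models** [TY, §4]. Let $\mathcal X$ be $\mathbb Q$-factorial, flat and projective of relative dimension two over $\mathcal O_K$, with reduced special fibre $Y$. If $(\mathcal X,Y)$ is dlt, one can run a terminating $(K_{\mathcal X}+Y)$-minimal model program over $\mathcal O_K$. This holds for all $p$; it is the mixed characteristic version of [HW, Theorem 1.6].

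We use (T5) only when $K_{\mathcal X}+Y$ is linearly equivalent to a vertical divisor. Every negative extremal ray is then negative on one component of $Y$ and positive on another. Thus the flips that occur are those of [TY, Theorem 1.3].

**Lemma 2.1.** *Let $X/K$ be a K3 surface with potentially good reduction, and let $\xi$ be a nef and big class. After a finite extension, there is a smooth model on whose special fibre $\xi$ is nef and big.*

*Proof.* For ample classes this follows from existence and termination of flops [LM, §4]. In general, choose an ample class $\eta$, put $m=\xi\cdot\eta$, and apply that result to $(m+1)\xi+\eta$.

If $\xi$ is not nef on the special fibre, there is a $(-2)$-curve $\delta$ with $\xi\cdot\delta=-u<0$. Then $w=\eta\cdot\delta>m$. The Gram determinant of $\xi,\eta,\delta$ is
$$2m^2-\xi^2w^2-2\xi^2\eta^2-2muw-\eta^2u^2<0.$$
This contradicts the Hodge index theorem. ∎

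## 3. The non-supersingular case

**Proposition 3.1.** *Suppose that a K3 surface $X/K$ has a regular projective model whose geometric special fibre has a non-uniruled component. Then $X$ has potentially good reduction.*

*Proof.* A surface dominating a non-uniruled surface is non-uniruled. By (T4) and (T3), we may therefore assume that $X$ has a regular projective model $\mathcal X$ with the following properties:

* its reduced special fibre $Y$ has simple normal crossings;
* some geometrically irreducible, non-uniruled component $D$ has multiplicity one.

Other components may have any multiplicity.

Run the program (T5), keeping the names $\mathcal X,Y,D$ for the successive transforms. Since $K_X=0$, the generic fibre never changes, and the program ends with $K_{\mathcal X}+Y$ nef.

At any stage, let $D^\nu$ be the normalization of $D$ and $\widetilde D$ its minimal resolution. Adjunction [Ko, §4.1] gives
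$$(K_{\mathcal X}+Y)|_{\widetilde D}=K_{\widetilde D}+B,\qquad B\ge0, \tag{3.1}$$
where $B$ pushes forward to the different on $D^\nu$. Since $\widetilde D$ is not ruled, a multiple of $K_{\widetilde D}$ is effective.

If a step contracted $D$, then (3.1) would be negative on a nef class of $\widetilde D$. One takes a fibre class if $D$ maps to a curve, and the pullback of an ample class if it maps to a point. This is impossible, so $D$ survives.

On the final model, $K_{\mathcal X}+Y$ is nef. Its degree against an ample class on the special fibre is zero, since this is so on the generic fibre. Hence it is numerically trivial on each component. By (3.1), $B=0$ and $K_{\widetilde D}\equiv0$.

Thus $D^\nu$ has only RDPs and the different vanishes. It follows that $D$ is regular in codimension one [Ko, Proposition 4.5]. Any other component meeting $D$ would meet it along a curve, by $\mathbb Q$-factoriality, and would contribute to the different. So $Y=D$ by connectedness. The special fibre is a generically reduced Cartier divisor on a normal scheme, so it equals $D$ as a scheme.

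The sheaf $\mathcal Q=\nu_*\mathcal O_{D^\nu}/\mathcal O_D$ has finite length. Flatness gives $\chi(\mathcal O_D)=2$, so
$$\chi(\mathcal O_{\widetilde D})=\chi(\mathcal O_{D^\nu})=2+h^0(\mathcal Q).$$
On the other hand, $K_{\widetilde D}\equiv0$ gives $\chi(\mathcal O_{\widetilde D})\le2$, with equality only for a K3 surface. Hence $\mathcal Q=0$, and $D$ is a K3 surface with RDPs. Apply (T2). ∎

**Proposition 3.2.** *Let $K$ have residue field $\mathbb F_q$. Suppose that $H^2(X_{\overline K},\mathbb Q_\ell)$ is unramified and has a Frobenius eigenvalue $\gamma$ of weight two with $\gamma/q$ not a root of unity. Then $X$ has potentially good reduction.*

*Proof.* Take a model as in (T3). After an unramified extension, the components $Y_i$ of its geometric reduced special fibre $Y$ are defined over the residue field.

The map $H^2(X_{K^{\rm nr}},\mathbb Q_\ell)\to H^2(X_{\overline K},\mathbb Q_\ell)$ is surjective, because inertia has $\ell$-cohomological dimension one. By absolute purity and proper base change, its source is filtered by subquotients of
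$$H^2(Y),\qquad \bigoplus_i H^1(Y_i)(-1),\qquad \bigoplus_{i<j} H^0(Y_i\cap Y_j)(-2).$$
The last two have weights three and four. The kernel of $H^2(Y)\to\bigoplus H^2(Y_i)$ has weights at most one. Thus $\gamma$ occurs in some $H^2(Y_i)$.

The second cohomology of a smooth projective uniruled surface is spanned by divisor classes. So this $Y_i$ is not uniruled, and Proposition 3.1 applies. ∎

## 4. Integral period spaces

### 4.1. Set-up

Fix $d\ge1$. Give the K3 lattice $\Lambda$ the quadratic form $Q(x)=-x^2/2$. Choose a primitive $h\in\Lambda$ with $h^2=2d$, and embed $L=h^\perp$ as follows:
$$L=E_8^2\oplus U^2\oplus(\mathbb Z,dx^2)\ \subset\ \widetilde L=E_8^2\oplus U^2\oplus(\mathbb Z^2,dx^2+xy+py^2).$$
The lattice $\widetilde L$ has signature $(20,2)$. Let $\lambda$ generate $L^\perp\subset\widetilde L$.

Over $\mathbb Z_p$ the last summand is a hyperbolic plane, in which all primitive vectors of norm $d$ are equivalent. So there is an isometry
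$$\iota:\Lambda\otimes\mathbb Z_p\xrightarrow{\ \sim\ }\widetilde L\otimes\mathbb Z_p,\qquad \iota|_L=\mathrm{id},\quad \iota(h)=c\lambda,\quad c\in\mathbb Z_p^\times .$$

We use the following schemes over $\mathbb Z_{(p)}$. Integral canonical models exist for all $p$; see [MP2] and [KM].

* $\widetilde S$ is the integral canonical model for $\operatorname{GSpin}(\widetilde L)$, with hyperspecial level at $p$ and sufficiently deep principal level elsewhere. It carries the Kuga–Satake abelian scheme $A$.
* $S$ is the normalization of $\widetilde S$ in the Shimura variety for $\operatorname{GSpin}(L)$ with the induced level.
* $F$ is the coarse Shimura variety over $\mathbb Q$ for $\operatorname{SO}(L)$, with level the discriminant kernel. We let $\mathcal F=\mathcal F_d$ be the normalization in $F$ of the coarse integral model for $\operatorname{SO}(\widetilde L)$ of level $\operatorname{SO}(\widetilde L)(\widehat{\mathbb Z})$.

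Both $S$ and $\mathcal F$ are normal, flat and quasi-projective of relative dimension $19$. The map $S\to\widetilde S$ is finite, and $S\to\mathcal F$ is finite and surjective.

Let $\mathcal M$ be the stack over $\mathbb Z_{(p)}$ of K3 surfaces with a nef class $\xi$ of square $2d$. We do **not** require $\xi$ to be primitive, since a primitive class may specialize to a multiple of $p$. This is a Deligne–Mumford stack of finite type; the construction in [Mau, §2] does not need primitivity. It is flat by [De].

Choose a scheme $T$ of finite type with an étale surjection to the orientation double cover of $\mathcal M$. On the primitive part of $T_{\mathbb Q}$ there is a quasi-finite surjective period map to $F$ [MP1]. By the Torelli theorem, a geometric point $b$ of $F$ determines a K3 surface $X_b$ up to isomorphism. Let
$$\Gamma\subset T\times\mathcal F$$
be the reduced closure of the graph of the period map.

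### 4.2. Facts on the Kuga–Satake construction

The following facts come from [MP1] and [MP2]. For treatments that include $p=2$, see [KM, Appendix A], [AGHM, §4] and [IIK, §§4–6].

**(K1)** The scheme $S$ is finite over a moduli scheme of polarized abelian varieties. In particular, a point over a discretely valued field extends to the valuation ring if $A$ has good reduction there.

**(K2)** For every prime $\ell$, the lattices give local systems $\Lambda_\ell$ and $\widetilde L_\ell\subset\operatorname{End}(T_\ell A)$ on $S[1/\ell]$. They have constant sections $h$ and $\lambda$ with the same orthogonal complement, and $\iota$ identifies $\Lambda_p$ with $\widetilde L_p$.

If $s$ is a point of characteristic zero above $b\in F$, there are isometries $H^2(X_b,\mathbb Z_\ell(1))\cong\Lambda_{\ell,s}$ taking $\xi$ to $h$. They are equivariant for an open subgroup of the Galois group. They identify $\xi^\perp\subset\operatorname{Pic}(X_b)_{\mathbb Q}$ with the special quasi-endomorphisms of $A_s$ orthogonal to $\lambda$.

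**(K3)** A point $x\in\widetilde S(k)$ has an associated self-dual quadratic $W$-lattice $H_x$ of rank $22$. It is a direct summand of the endomorphisms of the Dieudonné module of $A_x$. Frobenius is a semilinear isometry $\Phi$ of $H_x[1/p]$, and $(H_x+\Phi H_x)/H_x$ has length one. For any lift $s$ of $x$, the Breuil–Kisin functor recovers $H_x$ from $\widetilde L_{p,s}$.

Combining this with (K2) and [BMS, Theorem 14.6(iii)] gives the following. If $s\in S(\overline{\mathbb Z}_p)$ reduces to $x$, and its K3 surface has a smooth model with geometric special fibre $X_0$, then
$$H^2_{\rm cris}(X_0/W)(1)\cong H_x \tag{4.1}$$
compatibly with Frobenius.

**(K4)** The special endomorphisms of $A_x$ form a saturated, positive definite sublattice $L(x)\subset\operatorname{End}(A_x)$. The section $\lambda$ is a special endomorphism over $S$. In characteristic zero, special endomorphisms have $p$-adic realization in $\widetilde L_p$.

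Special endomorphisms of a given norm are represented by a finite unramified $\widetilde S$-scheme. The formal deformation locus of $\alpha\in L(x)$ is cut out by one equation. The tangent space of $\widetilde S_k$ at $x$ is the $20$-dimensional space $\operatorname{gr}^0(H_x/p)$, and the tangent space of this locus is $\alpha^\perp$.

**(K5)** Call $x$ *supersingular* if $A_x$ is supersingular. Equivalently, the Frobenius eigenvalues on $\widetilde L_{\ell,x}$ are roots of unity. In that case $L(x)$ has rank $22$. Hence
$$L(x)\otimes\mathbb Q_\ell=\widetilde L_{\ell,x}\otimes\mathbb Q\quad(\ell\neq p),\qquad L(x)\otimes\mathbb Z_p=H_x^{\Phi}.$$
We use the same terminology for points of $S(k)$ and $\mathcal F(k)$.

**(K6)** For $d=1$, the variety $F$ is the coarse moduli space of degree two K3 surfaces. The period map extends to a morphism from the smooth locus of $\mathcal M$ to $\mathcal F$. That locus contains all points of finite height.

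We also use that supersingular K3 surfaces have Picard number $22$ in every characteristic ([MP1], and [KM] as corrected in [IIK]).

Suppose that inertia acts on $H^2(X_b,\mathbb Q_\ell)$ through a finite quotient. Then an open subgroup of inertia acts on $T_\ell A$ by scalars, because the kernel of $\operatorname{GSpin}\to\operatorname{SO}$ is $\mathbb G_m$. By quasi-unipotence, $A$ has potentially good reduction. By (K1), the period point is integral. Thus Theorem A for $p$-adic fields follows from the next statement.

**Theorem 4.1.** *For every $d$, every $b\in\mathcal F_d(\overline{\mathbb Z}_p)$ is good, meaning that $X_b$ has potentially good reduction.*

By (K2), the cohomology of such an $X_b$ is potentially unramified and pure of weight two. Proposition 3.2 therefore gives:

**Lemma 4.2.** *Every point of $\mathcal F(\overline{\mathbb Z}_p)$ with non-supersingular reduction is good.*

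### 4.3. Supersingular lattices

The next lemma follows arguments of Ogus [Og] and Howard–Pappas [HP]. We give the proof to cover $p=2$.

**Lemma 4.3.** *If $x\in\widetilde S(k)$ is supersingular, then $L(x)\otimes\mathbb Z_p$ represents every unit. The supersingular locus has dimension at most $9$.*

*Proof.* Write $H=H_x$, $P=H^\Phi$ and $H_r=H+\Phi H+\dots+\Phi^rH$. Each $H_{r+1}/H_r$ has length at most one. Since $\Phi$ has slope zero, there is a first $\sigma\ge1$ with $\Phi H_\sigma=H_\sigma$. The dual of $H_\sigma$ is $\bigcap_i\Phi^iH=P\otimes W$. Both $H_\sigma/H$ and $H/(P\otimes W)$ have length $\sigma$.

For $1\le r<\sigma$, the distinct lattices $H_r$ and $\Phi H_r$ both contain $\Phi H_{r-1}$ with colength one. So they intersect in $\Phi H_{r-1}$. By induction, $\bigcap_i\Phi^iH_{\sigma-1}=P\otimes W$. The lattice $pH_\sigma$ is $\Phi$-stable and lies in $H_{\sigma-1}$, so it lies in $P\otimes W$. Therefore $P^\vee/P\cong(\mathbb Z/p)^{2\sigma}$.

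Suppose that $\sigma=11$. Then $(P^\vee,pQ)$ is a self-dual quadratic lattice. Indeed, its bilinear form is perfect, and $H_\sigma$ is generated by vectors on which $Q$ is integral. The images of $H$ and $\Phi H$ in $H_\sigma/pH_\sigma$ are maximal totally singular subspaces meeting in codimension one. Thus Frobenius exchanges the two families of such subspaces, and $P^\vee/pP^\vee$ is nonsplit. The signed discriminant of $P\otimes\mathbb Q_p$ is then not a square.

But $L(x)_{\mathbb Q}$ and $\widetilde L_{\mathbb Q}$ are isometric at all $\ell\ne p$, so they have the same discriminant. The signed discriminant of $\widetilde L$ is a square in $\mathbb Q_p$. This contradiction shows that $\sigma\le10$. Hence $P$ contains a self-dual plane, which represents every unit.

The lattices $L(x)$ have bounded discriminant, by the above and because $L(x)\otimes\mathbb Z_\ell\supset\widetilde L_{\ell,x}$ for $\ell\neq p$. So finitely many Gram matrices account for them all. For each, consider the finite $\widetilde S_k$-scheme of $22$-tuples of special endomorphisms with that Gram matrix.

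The image of $L(x)\otimes k$ in $\operatorname{Fil}^0(H/p)$ has dimension at least $12$, so its image in $\operatorname{gr}^0$ has dimension at least $11$. By (K4), the scheme of tuples has tangent dimension at most $9$ at a basis of $L(x)$. The dimension bound follows. ∎

## 5. Reduction to degree two

**Proposition 5.1.** *Let $x\in\mathcal F(k)$ be supersingular. If one lift of $x$ to $\mathcal F(\overline{\mathbb Z}_p)$ is good, then every lift is good.*

*Proof. Step 1: the fibre $\Gamma_x\subset T_k$ is finite.*

By (T1), every $t\in\Gamma_x(k)$ lifts to $\Gamma(\overline{\mathbb Z}_p)$. By (4.1), the crystal $H_t=H^2_{\rm cris}(X_t/W)(1)$ is isomorphic to $H_{x'}$ for one of the finitely many $x'\in S(k)$ above $x$.

Suppose that $\Gamma_x$ contains a curve. Its geometric generic K3 surface is supersingular, so has a Picard lattice $M$ of rank $22$. After shrinking and passing to an étale cover, we obtain a smooth connected affine curve $C$, unramified over $T_k$, on which the family is projective and $M$ is defined.

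Let $R$ be a $p$-adically complete smooth lift of $\mathcal O(C)$ over $W$. Let $\mathcal H$ be the value on $R$ of the relative second crystalline cohomology; we may assume that it is free. Chern classes and the intersection pairing give horizontal inclusions
$$M\otimes R\subset\mathcal H\subset p^{-m}M\otimes R$$
for some $m$.

For $t\in C(k)$, the lattice $H_t\subset M\otimes W[1/p]$ is determined by the kernel of $M\otimes W/p^m\to H_t/p^m$. After choosing an isomorphism $H_t\cong H_{x'}$, this map is induced by an element of the finite set $\operatorname{Hom}(M,H_{x'}^\Phi/p^m)$. So $H_t$ equals one fixed lattice $H'$ for infinitely many $t$.

An element of $R[1/p]$ that is integral at lifts of infinitely many points of $C$ lies in $R$. Apply this to the matrix comparing bases of $\mathcal H$ and $H'\otimes R$, and to its inverse. We get $\mathcal H=H'\otimes R$, with the trivial connection.

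Frobenius on each fibre is determined by its action on $M$, so it is independent of $t$. By Mazur's theorem [BO, Theorem 8.26], Frobenius determines the Hodge filtration on $H_t/p$. That filtration is therefore constant, and hence horizontal.

The pairing $H^1(T_{X_t})\times H^1(\Omega^1_{X_t})\to H^2(\mathcal O_{X_t})$ is perfect, so the Kodaira–Spencer map vanishes. This contradicts the unramifiedness of $C\to T_k$.

*Step 2.* By Lemma 2.1, a good lift of $x$ comes from $T(\overline{\mathbb Z}_p)$. It gives a point $\gamma\in\Gamma(k)$ above $x$. By Step 1, the map of strict henselizations
$$\mathcal O^{\rm sh}_{\mathcal F,x}\longrightarrow\mathcal O^{\rm sh}_{\Gamma,\gamma}$$
is finite. Both rings have dimension $20$, and the first is a domain because $\mathcal F$ is normal. So the map is injective.

By lying over, every lift $b:\mathcal O^{\rm sh}_{\mathcal F,x}\to\overline{\mathbb Z}_p$ extends to the second ring. The resulting point of $T(\overline{\mathbb Z}_p)$ is a smooth model of $X_b$. ∎

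**Proposition 5.2.** *Every supersingular point of $\mathcal F_d(k)$ has a lift $b\in\mathcal F_d(\overline{\mathbb Z}_p)$ such that $X_b$ has a nef class of square $2$.*

*Proof.* Choose $x\in S(k)$ above the given point. Put
$$E=\lambda^\perp\subset L(x)_{\mathbb Q},\qquad N_{\mathbb Q}=\mathbb Qh\oplus E.$$
Define a lattice $N\subset N_{\mathbb Q}$ by its completions. For $\ell\ne p$, take $\Lambda_{\ell,x}$. At $p$, take the inverse image of $L(x)\otimes\mathbb Z_p$ under the isometry $ah+v\mapsto ac\lambda+v$. These agree with the completions of $\mathbb Zh\oplus(E\cap L(x))$ at almost all primes, so $N$ exists.

The form $Q$ on $N$ has signature $(21,1)$. It represents $-1$ at every place, using Lemma 4.3 at $p$. So it represents $-1$ over $\mathbb Z$ [Ca, Chapter 9, Theorem 1.5]. By Borel density for $\operatorname{SO}(N)$, the integral solutions are Zariski dense in the quadric $Q=-1$.

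Let $R$ be the completed local ring of $S_W$ at $x$, and let $\mathfrak p_i$ be the minimal primes over $pR$. Let $E_i\subset L(x)_{\mathbb Q}$ be spanned by the special endomorphisms that deform to $R/\mathfrak p_i$. Each $E_i$ contains $\lambda$. It is a proper subspace: otherwise a $19$-dimensional component of $S_k$ would be supersingular, contrary to Lemma 4.3.

We can therefore choose $y=ah+v\in N$ with $Q(y)=-1$ and $v\notin\bigcup E_i$. Choose $a'\in\mathbb Q$ with $a'-ac\in\mathbb Z_p$. For some integer $n$ prime to $p$,
$$\alpha=n(a'\lambda+v)\in L(x).$$

The equation $\theta\in R$ of the deformation locus of $\alpha$ lies in no $\mathfrak p_i$. A minimal prime over $\theta$ has height one, so it does not contain $p$. Apply (T1) to the scheme of special endomorphisms over $S$. The pair $(x,\alpha)$ lifts to a pair $(s,\alpha)$ with $s\in S(\overline{\mathbb Z}_p)$. Let $b$ be the image of $s$.

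By (K2), $y$ defines a class in $\operatorname{Pic}(X_b)_{\mathbb Q}$ of square $2$. It is integral at every $\ell\ne p$ by the definition of $N$. It is integral at $p$ because
$$\iota(y)=\alpha/n+(ac-a')\lambda\in\widetilde L_{p,s}.$$
Hence $y\in\operatorname{Pic}(X_b)$. Up to sign, some Weyl group translate of $y$ is nef. ∎

## 6. Degree two

In this section $d=1$. A pair $(X,\xi)$ is *unigonal* if there is a class $e$ with $e^2=0$ and $e\cdot\xi=1$. Let $\mathcal F^u\subset\mathcal F$ be the closure of the unigonal divisor of $F$.

We treat two cases together. In each, $V$ is an affine space of equations over $\mathbb Z_{(p)}$, and $J$ is a unipotent group of coordinate changes.

**Case I.** Put $\mathcal B=\mathcal F\setminus\mathcal F^u$ and $n=3$. The space $V$ parametrizes double planes
$$z^2+az+b=0,$$
where $a,b$ are ternary forms of degrees $3,6$. They have weights $1,2$. The group $J$ consists of the substitutions $z\mapsto z+r$, where $r$ is a cubic form, of weight $1$.

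**Case II.** Let $\mathcal B$ be the normalization of $\mathcal F^u$, and put $n=2$. The space $V$ parametrizes Weierstrass surfaces over $\mathbb P^1$,
$$y^2+a_1xy+a_3y=x^3+a_2x^2+a_4x+a_6,$$
where $a_i$ is a binary form of degree $2i$ and has weight $i$. The group $J$ consists of the substitutions $x\mapsto x+r$, $y\mapsto y+sx+t$. The forms $r,s,t$ have degrees $4,2,6$ and weights $2,1,3$.

The weights define an action of $\mathbb G_m$. Put
$$G=J\rtimes(\operatorname{SL}_n\times\mathbb G_m),\qquad I=\mathcal O(V)^{J\rtimes\operatorname{SL}_n}.$$
The ring $I$ is graded by weight. Let $V^\circ$ be the locus of normal surfaces with at worst RDPs.

In characteristic zero, completing the square and the cube removes $J$. The following facts are then classical; see [Sh], [Mi], and [Hu] for the Torelli theorem and surjectivity of periods.

* **(C1)** The locus $V^\circ_{\mathbb Q}$ is open, its complement has codimension at least two, and its points are GIT-stable.
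* **(C2)** The period map $\pi:V^\circ_{\mathbb Q}\to\mathcal B_{\mathbb Q}$ is surjective, and its geometric fibres are the $G$-orbits.

**Lemma 6.1.** *Every point of $V(k)\setminus V^\circ(k)$ lifts to a point of $V(W)$ whose generic fibre is not in $V^\circ$.*

*Proof.* Since $G$ is smooth, we may first change coordinates by $G(k)$.

Suppose that the surface is not normal. In Case I, we claim that after a translation
$$(a,b)=(ga',g^2b')$$
for a form $g$ of positive degree. If the surface is not integral, the quadratic has a root, which is a cubic form, so we can make $b=0$. If it is integral, its normalization is Cohen–Macaulay, and hence a flat double plane $z'^2+a'z'+b'=0$. Then $z=gz'+r$, which proves the claim. Lifting $g,a',b'$ gives a non-normal surface.

In Case II, the fibres are integral, so non-normality means that the generic cubic is not regular. It has arithmetic genus one and a smooth rational point, so its non-regular point has degree one. The closure of that point is a section disjoint from the zero section. Moving it to $x=y=0$ gives $a_3=a_4=a_6=0$. Any lift with these coefficients zero is non-normal.

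Now suppose that the surface is normal and has a singular point that is not an RDP. Move it to the origin of an affine chart $z^2+a(u,w)z+b(u,w)=0$. In Case II, $u$ is the coordinate on $\mathbb P^1$ and $(w,z)=(x,y)$. We apply Lipman's analysis of double points [Li, §24], which holds in all characteristics.

1. The quadratic part is a square, since otherwise the point has type $A$. Translate $z$ by a linear form to make it $z^2$.
2. If the cubic part of $b$ vanishes, the equation has order at least $4$ for the weights $(1,1,2)$ on $(u,w,z)$. This does not occur in Case II.
3. Otherwise that cubic is a cube, since the point is not of type $D$. Make it a multiple of $w^3$.
4. The terms in $z^2,zu^2,u^4$ form a square, since the point is not of type $E_6$. Remove the last two by translating $z$ by a multiple of $u^2$.
5. The terms $u^3w$ and $u^5$ are now absent, since the point is not of type $E_7$ or $E_8$. So the equation has order at least $6$ for the weights $(1,2,3)$.

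All these coordinate changes belong to $G(k)$. Each of the two resulting conditions says that certain coefficients vanish, so we can preserve it in a lift. The weighted order of the lifted equation is at least the sum of the weights. Hence the lifted singularity is not canonical, and is not an RDP. ∎

The next lemma is GIT semistable reduction for the non-reductive group $G$. For $p=2,3$ we cannot in general remove $J$ by completing powers.

**Lemma 6.2.** *Let $v\in V(\overline{\mathbb Q}_p)$. Suppose that $f(v)\ne0$ for some homogeneous $f\in I$ of positive degree. Then the $G(\overline{\mathbb Q}_p)$-orbit of $v$ contains a point of $V(\overline{\mathbb Z}_p)$ at which some homogeneous $g\in I$ of positive degree is a unit.*

*Proof.* The orbit map $J\to V$, $j\mapsto j\cdot0$, is given in the two cases by
$$(2r,\ r^2)\qquad\text{and}\qquad(2s,\ 3r-s^2,\ 2t,\ 3r^2-2st,\ r^3-t^2).$$
In every characteristic, only the identity maps to zero. The map is homogeneous for positive weights, so it is finite.

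Put $m=\dim J_{\mathbb F_p}$. By graded Noether normalization modulo $p$, there are homogeneous $\psi_1,\dots,\psi_m\in\mathcal O(V)$ of positive degree whose pullbacks to $J_k$ vanish simultaneously only at the identity. By graded Nakayama, the map
$$J\times V\to\mathbb A^m\times V,\qquad (j,w)\mapsto(\psi(jw),w)$$
is finite. It is flat and surjective, since both sides are regular and integral of the same dimension.

Thus $\Sigma=\{(j,w):\psi(jw)=0\}$ is finite, flat and surjective over $V$. The projection is equivariant for the action $j'(j,w)=(jj'^{-1},j'w)$. For each coordinate $\kappa$ on $V$, the function $\kappa(jw)$ on $\Sigma$ is $J$-invariant. Its characteristic polynomial over $\mathcal O(V)$ therefore has homogeneous $J$-invariant coefficients.

Choose a finitely generated, graded, $\operatorname{SL}_n$-stable subalgebra $B\subset\mathcal O(V)^J$ containing $f$ and all these coefficients. It has the following property:

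$(*)$ If $B$ takes integral values at $w\in V(\overline{\mathbb Q}_p)$, then some $J(\overline{\mathbb Q}_p)$-translate of $w$ is integral.

Indeed, take $(j,w)\in\Sigma$. The coordinates of $jw$ satisfy monic equations with integral coefficients.

By Seshadri [Se], $B^{\operatorname{SL}_n}$ is finitely generated. Moreover, the quotient map from $\operatorname{Spec}B$ sends closed invariant subsets to closed subsets, also over $\mathcal O_K$. Rescale $v$ so that the positive-degree homogeneous generators of $B^{\operatorname{SL}_n}$ are integral at $v$ and one of them, $g$, is a unit. This is possible because $f(v)\neq0$. Enlarge $K$ so that $v\in V(K)$.

Consider the closure in $\operatorname{Spec}(B\otimes\mathcal O_K)$ of the $\operatorname{SL}_n$-orbit of the image of $v$. Its image in the quotient is closed and contains the generic point of an $\mathcal O_K$-section. So the closure meets the special fibre. By (T1), $B$ takes integral values at some $\operatorname{SL}_n(\overline{\mathbb Q}_p)$-translate of $v$. Now apply $(*)$. Neither translation changes the value of $g$. ∎

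Let $V^{\rm def}$ be the domain of definition of the rational map $\pi:V\dashrightarrow\mathcal B$.

**Lemma 6.3.** *Every $\beta\in\mathcal B(\overline{\mathbb Z}_p)$ with non-supersingular reduction equals $\pi(v)$ for some $v\in V^{\rm def}(\overline{\mathbb Z}_p)$.*

*Proof.* By Lemmas 4.2 and 2.1, $(X_\beta,\xi)$ has a smooth model with $\xi$ nef on the special fibre $X_0$. This fibre has finite height. We first construct an integral equation $v$ with both fibres in $V^\circ$.

*Case I.* The pair $(X_0,\xi)$ is not unigonal. Otherwise $e$ and $\xi$ would span a unimodular lattice, and so have independent classes in $H^1(\Omega^1_{X_0})$. The triple $(X_0,\xi,e)$ would then lift to $W$. By (K6), the reduction of $\beta$ would lie in $\mathcal F^u$.

The usual argument now shows, in any characteristic, that $|\xi|$ is free. We have $h^0(\xi)=3$, and positive multiples of $\xi$ have no higher cohomology [Hu, Chapter 2]. Let $M$ be the moving part. If $M^2=0$, then $M=2e$ and $0<2e\cdot\xi\le2$, which is excluded. So $M^2\ge2$, and the Hodge index theorem gives $M=\xi$. A base point would make the map to $\mathbb P^2$ birational or composed with a pencil, and both are impossible.

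The relative Proj of the section ring of $\xi$ is therefore a flat double plane with RDP fibres. It has an equation $v\in V(\overline{\mathbb Z}_p)$.

*Case II.* Write $\xi=2e+o$, where $e$ and $o$ are the fibre and section classes of the generic surface. They span a unimodular lattice. So the roots of $\operatorname{Pic}(X_0)$ orthogonal to $\xi$ are $\pm o$ and the roots orthogonal to both $e$ and $o$. The effective class $o$ is a sum of $(-2)$-curves orthogonal to $\xi$, and is therefore irreducible.

Suppose that a $(-2)$-curve $\delta$ has $e\cdot\delta<0$. The reflection of $e$ in $\delta$ has positive degree $1+(e\cdot\delta)(\xi\cdot\delta)$ against $\xi$. This forces $\xi\cdot\delta=0$, which contradicts the description of the roots. Thus $e$ is nef.

The model is therefore a genus one fibration over $\mathbb P^1$ with section $o$. Its Weierstrass model has RDP fibres and gives $v$. The special fibre may be quasi-elliptic.

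It remains to show that $\pi$ is defined at the reduction $v_0$ of $v$. Let $Z\subset V\times\mathcal B$ be the closure of the graph of $\pi$. Its fibre over $v_0$ contains the reduction of $(v,\beta)$.

By (T1) and (T2), each $k$-point of this fibre comes from a $\overline{\mathbb Z}_p$-point of $\mathcal M$ with special fibre $(X_0,\xi)$. By (K6), all these $k$-points have the same image in $\mathcal F$. So the fibre is finite and nonempty. The map $Z\to V$ is separated and birational, and $V$ is normal. By Zariski's main theorem, $\pi$ is defined at $v_0$. ∎

**Proposition 6.4.** *In both cases, every $\beta\in\mathcal B(\overline{\mathbb Z}_p)$ is good.*

*Proof.* Let $\mathcal U\subset\mathcal B$ be an affine open neighbourhood of the reduction of $\beta$. The components of $\mathcal U_k$ have dimension $19$ or $18$. By Lemma 4.3, the non-supersingular points are dense in $\mathcal U_k$.

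*Step 1: $\pi^{-1}(\mathcal U)=V_f$ for a homogeneous $f\in I$ of positive degree.* Here $V_f$ is the locus where $f$ is invertible.

The open set $V^{\rm def}$ contains $V^\circ_{\mathbb Q}$. It meets the special fibre by Lemma 6.3. Its complement therefore has codimension at least two.

The open immersion $\pi^{-1}(\mathcal U)\to V^{\rm def}$ is affine, so its complement has pure codimension one. Since $\mathcal O(V)$ is factorial, $\pi^{-1}(\mathcal U)=V^{\rm def}\cap V_f$ for some $f$. As $\mathcal U$ is affine, $\pi$ extends over $V_f$ by Hartogs' theorem. Thus $\pi^{-1}(\mathcal U)=V_f$.

The generic fibre of this set is $G_{\mathbb Q}$-stable. So $f$ is a semi-invariant, that is, a homogeneous element of $I$. If it had degree zero, the $\mathbb G_m$-invariant map $\pi$ would be defined at the origin of $V_{\mathbb Q}$ and would be constant. So $\deg f>0$.

*Step 2: the degree zero part $I_{(f)}$ of $I[1/f]$ lies in $\pi^*\mathcal O(\mathcal U)$.*

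Let $\varphi\in I_{(f)}$. By (C2) and normality, it descends to a regular function on $\mathcal U_{\mathbb Q}$. By Lemma 6.3, each point of $\mathcal U(\overline{\mathbb Z}_p)$ with non-supersingular reduction comes from $V_f(\overline{\mathbb Z}_p)$. So $\varphi$ takes an integral value at each such point.

If $\varphi$ had a pole along a component of the special fibre, then $1/\varphi$ would be regular and vanish at a general point of that component. We could take this point non-supersingular, and lifting it by (T1) would give a non-integral value. Thus $\varphi$ has no poles on the normal scheme $\mathcal U$.

*Step 3: $V_f\subset V^\circ$ on $k$-points and on geometric points of characteristic zero.*

Let $v\in V_f$ have characteristic zero. By (C2), there is $v'\in V^\circ$ with $\pi(v')=\pi(v)$. By Step 2, the two points have the same image in the GIT quotient $\operatorname{Proj}I_{\mathbb Q}$. Since $v'$ is stable, they lie in the same orbit. Hence $v\in V^\circ$. The assertion for $k$-points follows from Lemma 6.1, because $V_f$ is open.

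*Step 4.* Choose $v\in V^\circ(\overline{\mathbb Q}_p)$ above the generic point of $\beta$. Then $f(v)\ne0$. By Lemma 6.2, we may assume that $v$ is integral and that $g(v)$ is a unit, for some homogeneous $g\in I$ of positive degree. By Step 2,
$$\frac{g(v)^{\deg f}}{f(v)^{\deg g}}$$
is the value at $\beta$ of a regular function on $\mathcal U$, so it is integral. Therefore $f(v)$ is a unit. By Step 3, the reduction of $v$ has only RDPs. Apply (T2). ∎

*Proof of Theorem 4.1.* Let $b\in\mathcal F_d(\overline{\mathbb Z}_p)$ have reduction $x$. By Lemma 4.2, we may assume that $x$ is supersingular.

Suppose first that $d=1$. If $x\notin\mathcal F^u$, apply Case I of Proposition 6.4. If $x\in\mathcal F^u$, then (T1) and Case II give a good lift of $x$. So $b$ is good by Proposition 5.1.

For general $d$, Proposition 5.2 gives a lift $b'$ of $x$ such that $X_{b'}$ has a nef class of square $2$. Its cohomology is potentially unramified, so it defines a point of $\mathcal F_1(\overline{\mathbb Z}_p)$. Hence $b'$ is good by the case $d=1$. Proposition 5.1 shows that $b$ is good. ∎

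## 7. Arbitrary discrete valuation rings

**Lemma 7.1.** *Let $R$ be a valuation ring with algebraically closed fraction field and residue characteristic $p$. Then $\Gamma(R)\to\mathcal F(R)$ is surjective.*

*Proof.* For $R=\overline{\mathbb Z}_p$, this is Theorem 4.1 together with Lemma 2.1.

By Raynaud–Gruson [RG], there is a blow-up $\mathcal F'\to\mathcal F$ such that the strict transform $\Gamma'\to\mathcal F'$ is flat. It is an isomorphism over some dense open $F^\circ\subset F$. The map $\Gamma'\to\mathcal F'$ is quasi-finite, since it is flat with finite generic fibre.

By (T1), every $k$-point of $\mathcal F'$ has a $\overline{\mathbb Z}_p$-lift with generic point in $F^\circ$. The image of that lift in $\mathcal F$ comes from $\Gamma$, so the lift itself comes from $\Gamma'$. Thus the open image of $\Gamma'$ contains the whole special fibre of $\mathcal F'$.

Now lift a given $R$-point of $\mathcal F$ to $\mathcal F'$, using properness. The pullback of $\Gamma'$ is flat, quasi-finite and of finite presentation over $R$, with nonempty closed fibre. Since $R$ is henselian, it has a nonempty open subscheme that is finite and flat over $R$. This has a section, because $R$ is integrally closed in an algebraically closed field. ∎

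*Proof of Theorem A.* Let $K$ be as in the theorem, and assume that inertia acts through a finite quotient. After a finite extension, choose a primitive polarization on $X$, of degree $2d$ say, and a corresponding point $t\in T(K)$. Let $\mathcal O_{\overline K}$ be the valuation ring of $\overline K$.

Suppose that $K$ has characteristic zero. As explained before Theorem 4.1, the period point extends to $\mathcal F(\mathcal O_{\overline K})$. Lemma 7.1 lifts it to $\Gamma(\mathcal O_{\overline K})$. This gives a smooth model of $X_{\overline K}$, which is defined over a finite extension of $K$.

Suppose that $K$ has characteristic $p$. Since $T$ is flat, after a finite extension $t$ lifts to $t_1\in T(R_1)$, where $R_1$ is a complete discrete valuation ring of characteristic zero with residue field $K$. After a further finite extension, its period point lifts to $s_1\in S(R_1)$, by (K1).

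By (K2) and smooth and proper base change, the fibre of $\Lambda_\ell$ at the reduction $s\in S(K)$ of $s_1$ is $H^2(X_{\overline K},\mathbb Z_\ell(1))$, up to restriction to an open Galois subgroup. As before, $A_s$ has potentially good reduction. So $s$ extends to $S(\mathcal O_{\overline K})$.

Let $\overline R_1$ be the valuation ring of an algebraic closure of $\operatorname{Frac}R_1$. Its residue field is $\overline K$. Let $R\subset\overline R_1$ be the inverse image of $\mathcal O_{\overline K}$. This is a valuation ring with the same fraction field. The point $s_1$ and the extension of $s$ glue to give a point of $\mathcal F(R)$. Lemma 7.1 lifts it to $\Gamma(R)$, and we obtain $t_2\in T(R)$.

Over $\overline R_1$, the points $t_1$ and $t_2$ define smooth K3 families with isomorphic generic fibres, by the Torelli theorem. Both families are defined over a finite extension of $R_1$. By Matsusaka–Mumford ([MM]; see [LM, §4] for algebraic spaces), their special fibres are birational, and hence isomorphic. Therefore the image of $t_2$ in $T(\mathcal O_{\overline K})$ is a smooth model of $X_{\overline K}$. It is defined over a finite extension of $K$. ∎

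*Proof of Corollary B.* A K3 surface with potentially good reduction satisfies $(\star)$. So (1) follows from Theorem A and [LM, Theorem 1.3].

The cohomology of a K3 surface with complex multiplication is potentially unramified [Mat, proof of Theorem 6.3]. This gives (2).

The proof of [Ta, Theorem 2] uses $(\star)$ only to obtain potentially good reduction of a K3 surface with complex multiplication. So (3) follows from (2). ∎
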